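# Moving branch points and braid groups in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a smooth projective curve of genus at least $2$ over an algebraically closed field of characteristic $p>0$. We show that every finite étale cover of the space of $n$ distinct points on $C$ is tame and lifts to characteristic zero. The full fundamental group of this space is therefore a quotient of the profinite pure surface braid group. For $n\ge 2$ this fails for every other smooth curve. We deduce a converse to Grothendieck's theorem on deforming covers of order prime to $p$. No wildly ramified cover of $C$ can be carried to all positions of its branch points. A Galois cover with enough branch points of each type can be so carried if and only if its inertia groups generate a group of order prime to $p$.

## §1. Introduction.

This paper concerns the following question about a smooth projective curve $C$ over an algebraically closed field $k$ of characteristic $p>0$.

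**Question 1.1.** *Which Galois covers of $C$ can be deformed, without degenerating, as their branch points range over all sets of distinct points of $C$?*

To make this precise, let $F_n=F_n(C)\subset C^n$ be the complement of the diagonals. The fibre of the projection $F_{n+1}\to F_n$ over $c=(c_1,\dots,c_n)$ is the curve $Z=C-\{c_1,\dots,c_n\}$. Let $Y\to C$ be a connected $G$-Galois cover that is étale over $Z$. We call it *movable* if there are a connected finite étale cover $F'\to F_n$ and a $G$-Galois étale cover of $F'\times_{F_n}F_{n+1}$ whose fibre at some point of $F'$ over $c$ is $Y|_Z$.

In characteristic $0$ every cover is movable. By Grothendieck's specialization theorem [Gr, XIII], the same holds in characteristic $p$ if $p$ does not divide $|G|$. For arbitrary $G$, tame covers deform uniquely with their branch points, so their Hurwitz spaces are étale over $F_n$ ([Fu], [We]). For tame covers, then, Question 1.1 asks which components of these spaces are finite over $F_n$.

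Fulton [Fu] proved finiteness for simply branched covers of the line of degree less than $p$. Bouw and Wewers [BW] analyzed the degenerations of certain four-point covers of the line when $p$ exactly divides $|G|$. Tamagawa [Ta] showed that the tame fundamental group varies in every non-isotrivial family of hyperbolic curves over $\bar{\mathbb F}_p$. So some covers must degenerate, but his theorem does not say which. We prove:

**Theorem 1.2.** *Suppose that $C$ has genus at least $2$. Let $Y\to C$ be a connected $G$-Galois cover, and let $N\subset G$ be the subgroup generated by all its inertia groups.*

*a) If the cover is movable, then it is tamely ramified.*

*b) Suppose that each conjugacy class of non-trivial inertia groups occurs over at least $|G|^3$ points of $C$. Then the cover is movable if and only if $p$ does not divide $|N|$.*

Both parts fail in genus $0$ and $1$ (Example 5.5(a)). The theorem leaves open the case of tame covers with $p\mid |N|$ in which some class of inertia groups occurs only a few times.

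Theorem 1.2 rests on a result about $F_n$ itself. The prime-to-$p$ fundamental group of $F_n$ is known from topology, and such quotients are studied in detail in [MT]. One might expect the full group to be very large, since $F_n$ is fibred in affine curves. In Theorem 4.1 we show that in genus at least $2$ it has no wild part at all, and that every étale cover of $F_n$ lifts to characteristic $0$. In Corollary 4.4 we determine, for every smooth curve, where the homotopy sequence of $F_{n+1}\to F_n$ is exact. The two main tools are a numerical obstruction to wild ramification along a section (§2) and a form of Abhyankar's lemma for hyperplane arrangements (§3). Theorem 1.2 is proved in §5.

*Notation and terminology:* Throughout, $k$ is algebraically closed of characteristic $p>0$. Varieties over $k$ are separated and irreducible. A *$G$-Galois étale cover* is a torsor under the finite group $G$; it may be disconnected. Such a cover is *tame along* a prime divisor if its inertia groups at the generic point of the divisor have order prime to $p$.

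A finite étale cover of a smooth variety $U$ is *tame* if its pullback to every smooth curve mapping to $U$ is tamely ramified at infinity. If $U$ is the complement of a normal crossings divisor in a smooth proper variety, this is equivalent to tameness along each component of that divisor [KS, Thm. 1.1].

We use two forms of Abhyankar's lemma [Gr, XIII, §5].

- The *absolute* form concerns a $G$-Galois étale cover of the complement of a normal crossings divisor that is tame along each component. Locally, the cover extends to an étale cover after one adjoins $m$-th roots of the equations of the components, where $m$ is the prime-to-$p$ part of $|G|$.
- The *relative* form [Gr, XIII, 5.5] concerns a relative normal crossings divisor in a smooth scheme over a discrete valuation ring of mixed characteristic $(0,p)$. It gives the same conclusion for every $G$-Galois étale cover of the complement. In particular the ramification indices along the divisor are prime to $p$, and the closed fibre of the cover is tame along the divisor.

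## §2. Ramification along a negative section.

We begin with families over a complete curve. Related rigidity results, for $p$-groups and for inertia groups $\mathbb Z/p\rtimes\mu_m$, come from the affine moduli spaces of Harbater [Ha] and Pries [Pr]. The argument here compares two computations of a degree, and it applies to any group.

**Proposition 2.1.** *Let $X\to B$ be a smooth morphism from a surface to a smooth projective curve. Let $\Sigma\subset X$ be a section whose normal bundle has negative degree. If $V\to X-\Sigma$ is a $G$-Galois étale cover, then its geometric generic fibre over $B$ is tamely ramified at $\Sigma$.*

*Proof.* The hypotheses are preserved if $B$ is replaced by its normalization in a finite extension of $K=k(B)$, separable or not. Let $\pi:Y\to X$ be the normalization of $X$ in $V$. After such a replacement, we may assume that $Y_K$ is smooth over $K$ and that its points over $\Sigma$ are $K$-rational.

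Say there are $m$ such points, each with ramification index $e$ and different exponent $d$. Their closures $R_1,\dots,R_m$ are finite and birational over $\Sigma$, and hence isomorphic to $\Sigma$. Let $\mathcal I$ be the ideal sheaf of $\Sigma$, and put $\nu=\deg \mathcal I/\mathcal I^2>0$.

Since $Y$ is normal of dimension $2$ and $X$ is smooth, $\mathcal A=\pi_*\mathcal O_Y$ is locally free. Its discriminant is a section of $(\det\mathcal A)^{-2}$ with divisor $md\,\Sigma$. Therefore
$$2\deg(\mathcal A/\mathcal I\mathcal A)=md\nu. \tag{1}$$

Let $\mathcal A_j\subset\mathcal A$ consist of the functions that vanish to order at least $j$ along every $R_i$. A local equation of $\Sigma$ has divisor $e\sum R_i$ on the normal surface $Y$. So $\mathcal A_{ej}=\mathcal I^j\mathcal A$.

Let $\mathcal L_{ij}$ be the quotient of $\mathcal A_j$ by those of its sections that vanish to order greater than $j$ along $R_i$. This is a torsion-free coherent $\mathcal O_\Sigma$-module of rank one, so it is a line bundle. The natural map
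$$\mathcal A_j/\mathcal A_{j+1}\longrightarrow \bigoplus_{i=1}^m\mathcal L_{ij}$$
is injective, and it is an isomorphism at the generic point of $\Sigma$.

We have $\mathcal L_{i0}=\mathcal O_{R_i}=\mathcal O_\Sigma$, and hence $\mathcal L_{i,ej}=(\mathcal I/\mathcal I^2)^{\otimes j}$. Multiplication gives a non-zero map $\mathcal L_{ij}^{\otimes e}\to\mathcal L_{i,ej}$. So $\deg\mathcal L_{ij}\le j\nu/e$. Summing over $i$ and over $0\le j<e$ gives
$$2\deg(\mathcal A/\mathcal I\mathcal A)\le m(e-1)\nu. \tag{2}$$
By (1) and (2), $d\le e-1$. This holds only for tame ramification [Se, III, §6, Prop. 13]. ∎

*Remark.* The fibration is needed for the first step, which removes inseparable residue extensions along $\Sigma$ while keeping the surface smooth. On a general surface, wild ramification can occur along a negative definite configuration of curves. Artin's coverings of rational double points [Ar] give examples.

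We now allow a base of any dimension, and tame ramification in the vertical direction. Let $f:X\to S$ be a smooth morphism of relative dimension one between smooth varieties, with a section $\Sigma$. We regard the normal bundle $\mathcal N$ of $\Sigma$ as a line bundle on $S$. Let $H\subset S$ be a reduced divisor, possibly empty. Let $V$ be a $G$-Galois étale cover of $X-(\Sigma\cup f^{-1}H)$, and let $I$ be one of its inertia groups along $\Sigma$.

**Lemma 2.2.** *There is a dense open set $S_0\subset S-H$ such that, for every geometric point $s$ of $S_0$, the inertia groups of $V_s$ at $\Sigma_s$ have order $|I|$.*

*Proof.* Let $Y$ be the normalization of $X$ in $V$, and let $K=k(S)$. The group $I$ is the stabilizer of a geometric point of $Y$ over the generic point of $\Sigma$. Since $Y_K$ is normal, $Y_{\bar K}$ is unibranch. So the normalization of $Y_{\bar K}$ is a smooth curve with exactly $(G:I)$ points over $\Sigma$.

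This curve and these points are defined over a finite extension of $K$. Spread them out over a variety $S'$ that dominates $S-H$. After shrinking $S'$ we obtain a finite morphism $Y'\to X\times_S S'$ extending $V$, such that $Y'$ is smooth over $S'$ and the reduced inverse image of $\Sigma$ consists of $(G:I)$ disjoint sections. Each geometric fibre of $Y'$ is then the normalization of $X_s$ in $V_s$. Take for $S_0$ any dense open subset of the image of $S'$. ∎

**Theorem 2.3.** *In the above situation, assume that $V$ is tame along each component of $f^{-1}H$. Assume also that every dense open subset of $S$ meets the image of a morphism $h:B\to S$ from a smooth projective curve such that*

*i) $\deg h^*\mathcal N<0$, and*

*ii) $h(B)$ avoids the singular locus of $H$.*

*Then $V$ is tame along $\Sigma$.*

*Proof.* Choose $h$ whose image meets the set $S_0$ of Lemma 2.2. Let $m$ be the prime-to-$p$ part of $|G|$. Replacing $B$ by a finite cover, we may assume that $m$ divides every multiplicity of the divisor $h^*H$.

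By (ii) and Abhyankar's lemma, the pullback of $V$ now extends to an étale cover of the complement of the section in $X\times_S B$. Apply Proposition 2.1 to the component of $X\times_S B$ that contains the section. It shows that the geometric generic fibre over $B$ is tamely ramified at $\Sigma$. The generic point of $B$ maps into $S_0$, so $|I|$ is prime to $p$. ∎

## §3. Hyperplane arrangements.

If a divisor does not have normal crossings, then a cover that is tame along each of its components can become wild on a curve; see [KS]. We show that this does not happen for arrangements.

A reduced divisor $D$ on a smooth variety $X$ is *locally an arrangement* if every closed point has an étale neighbourhood with étale coordinates, vanishing at the point, in which $D$ is defined by a product of linear forms.

**Theorem 3.1.** *Let $D\subset X$ be locally an arrangement. Let $V\to X-D$ be a $G$-Galois étale cover that is tame along each component of $D$. Then $V$ has tamely ramified pullback under every $k$-morphism $\gamma:\operatorname{Spec}k[[z]]\to X$ whose image is not contained in $D$.*

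*Proof.* Let $\xi$ be the image of the closed point. Say that $D$ has *type $d$* at $\xi$ if there are étale coordinates $x_1,\dots,x_d,y_1,\dots,y_s$ vanishing at $\xi$ in which $D$ is given by
$$y_1\cdots y_r\cdot\ell(x_1,\dots,x_d)=0,$$
where $0\le r\le s$ and $\ell$ is a product of linear forms. By hypothesis $D$ has type $\dim X$. We use induction on $d$.

If $d\le1$ or $\ell$ is constant, then $D$ has normal crossings at $\xi$, and Abhyankar's lemma applies. So assume that $d\ge2$ and that $\ell$ is not constant.

We are free to replace $X$ by an étale neighbourhood of $\xi$, since $\gamma$ lifts to any such neighbourhood. Let $L\subset X$ be the locus $x_1=\dots=x_d=0$, which we may take to be connected. The map $y:L\to\mathbb A^s$ is étale. So the diagonal copy of $L$ is a connected component of the inverse image of $L$ in $X\times_{\mathbb A^s}L$. Passing to a neighbourhood of this copy, we may assume that there is a retraction $q:X\to L$ with $y\circ q=y$. Then $(x,q):X\to\mathbb A^d\times L$ is étale.

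Let $\tilde X$ be the blow-up of $X$ along $L$, with exceptional divisor $E=\mathbb P^{d-1}\times L$. The morphism
$$f=([x_1:\dots:x_d],q):\tilde X\to E$$
is smooth of relative dimension one. The divisor $E$ is a section of $f$, with normal bundle $\mathcal O(-1)$. The inverse image of $D$ is $E\cup f^{-1}H$, where $H\subset E$ is given by $y_1\cdots y_r\ell=0$. The components of $f^{-1}H$ are strict transforms of components of $D$, so $V$ is tame along them.

Through each closed point of $E-H$ there is a line, in a fibre of $E\to L$, that avoids the singular locus of $H$. By Theorem 2.3, $V$ is tame along $E$.

Now $\gamma$ lifts to $\tilde X$. After a linear change of the $x_i$, its closed point maps to $([0:\dots:0:1],\xi)$. Use the coordinates $x_1/x_d,\dots,x_{d-1}/x_d$ there, and count $x_d$ among the $y$'s. In these coordinates $E\cup f^{-1}H$ has type $d-1$. The inductive hypothesis completes the proof. ∎

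## §4. Covers of configuration spaces.

In this section $C$ is any smooth connected curve over $k$. Let $R$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$. A *model* $\mathcal C$ of $C$ over $R$ is the complement of finitely many disjoint sections in a smooth projective $R$-curve, together with an identification of its closed fibre with $C$. Models exist over every such $R$. A finite étale cover of $F_n(C)$ *lifts to characteristic $0$* if it is the closed fibre of a finite étale cover of $F_n(\mathcal C)$ for some model $\mathcal C$.

**Theorem 4.1.** *For each $n\ge2$, the following conditions are equivalent:*

*i) $C$ is projective of genus at least $2$.*

*ii) Every finite étale cover of $F_n(C)$ is tame.*

*iii) Every finite étale cover of $F_n(C)$ lifts to characteristic $0$.*

*iv) $\pi_1(F_n(C))$ is topologically finitely generated.*

*When they hold, every such cover lifts over every model, and $\pi_1(F_n(C))$ is a quotient of the profinite completion of the pure braid group on $n$ strands of a closed orientable surface of the same genus as $C$.*

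The two sides of this dichotomy come from the next two lemmas. The first is an application of Keel's theorem [Ke, Thm. 0.2]. That theorem says that a nef line bundle $\mathcal L$ on a projective variety in characteristic $p$ is semiample if it is semiample on the reduced union of the subvarieties $W$ with $\mathcal L^{\dim W}\cdot W=0$. The line bundle used below is one considered by Keel; for its relation to complete families of pointed curves, see [Ch].

**Lemma 4.2.** *Let $C$ be projective of genus at least $2$, and let $n\ge1$. Every closed point $c\in F_n$ lies in the image of a morphism $h=(h_1,\dots,h_n):B\to F_n$, where $B$ is a smooth projective curve and $h_1$ is not constant.*

*Proof.* For $n=1$ take $B=C$. For $n>1$, suppose that $h:B\to F_{n-1}$ has been found, with $h(b)=(c_1,\dots,c_{n-1})$. The graphs $\Sigma_i\subset B\times C$ of the $h_i$ are disjoint. Put
$$\mathcal L=\mathrm{pr}_2^*\omega_C\,(\Sigma_1+\dots+\Sigma_{n-1}).$$
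The normal bundle of $\Sigma_i$ is $h_i^*\omega_C^{-1}$, so $\mathcal L$ is trivial on each $\Sigma_i$.

Any other irreducible curve either dominates $C$, or is of the form $B\times\{x\}$ and so meets $\Sigma_1$. In both cases $\mathcal L$ has positive degree on it. Also $\mathcal L^2=\mathcal L\cdot\mathrm{pr}_2^*\omega_C>0$. By Keel's theorem, a power of $\mathcal L$ defines a morphism $\phi$ to projective space, with connected fibres, that contracts exactly the curves $\Sigma_i$.

The point $\phi(b,c_n)$ therefore differs from the points $\phi(\Sigma_i)$. Choose a hyperplane through $\phi(b,c_n)$ that misses every $\phi(\Sigma_i)$. Let $B'$ be a component of its inverse image that contains $(b,c_n)$. Then $B'$ is a complete curve disjoint from the $\Sigma_i$. In particular it is not a fibre over $B$, so it dominates $B$. Its normalization maps to $F_n$ as required. ∎

**Lemma 4.3.** *Suppose that $C$ is affine, or projective of genus at most $1$. Let $Z$ be a closed fibre of $F_{n+1}\to F_n$, where $n\ge1$.*

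*a) There is a morphism $\phi$ from $F_{n+1}$ to a smooth affine variety $A$ that restricts to a closed immersion on each closed fibre. Unless $n=1$ and $C$ is projective of genus $1$, there is a closed fibre $Z'$ with $\phi(Z')\cap\phi(Z)=\emptyset$.*

*b) The map $\pi_1(Z)\to\pi_1(F_{n+1})$ is injective.*

*Proof.* a) If $C$ is affine, then so is $F_{n+1}$. The same is true if $C=\mathbb P^1$, because the sum of the diagonals is then ample. In these cases let $\phi$ be the identity. If $C$ is an elliptic curve, take $A=F_n(C-\{0\})$ and $\phi(x)=(x_2-x_1,\dots,x_{n+1}-x_1)$.

b) Representations of $\pi_1(Z)$ over $\mathbb F_p$ correspond to finite projective $\mathcal O(Z)$-modules $M$ with an isomorphism $\mathrm{Frob}^*M\to M$, and similarly for $A$ [Ka, Prop. 4.1.1]. Let $\rho$ be such a representation. The module of $\rho\oplus\rho^\vee$ has trivial determinant, so it is free over the Dedekind ring $\mathcal O(Z)$. Thus $\rho\oplus\rho^\vee$ is given by an invertible matrix $a$.

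The matrix $\mathrm{diag}(a,a^{-1})$ is a product of elementary matrices, so it lifts to an invertible matrix over $\mathcal O(A)$. Hence $\rho$ is a direct summand of the restriction of a representation of $\pi_1(A)$. Every finite group has a faithful representation over $\mathbb F_p$, so $\pi_1(Z)\to\pi_1(A)$ is injective. This map factors through $\pi_1(F_{n+1})$. ∎

*Proof of Theorem 4.1.* Assume (i), and let $V\to F_n$ be a Galois étale cover. The variety $F_n$ is the complement in $F_{n-1}\times C$ of the disjoint sections $\Sigma_i=\{x_n=x_i\}$. The normal bundle of $\Sigma_1$ is $\mathrm{pr}_1^*\omega_C^{-1}$, which has negative degree on the curves of Lemma 4.2.

Apply Theorem 2.3 with $S=F_{n-1}$, with $H$ empty, and with $X$ the complement of the $\Sigma_i$ for $i>1$. It shows that $V$ is tame along the diagonal $x_1=x_n$. By symmetry it is tame along every diagonal $x_i=x_j$ of $C^n$.

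The union of the diagonals is locally an arrangement. Indeed, at a point $(c_1,\dots,c_n)$ choose a local parameter $z_i$ at each $c_i$, using the same parameter whenever two of the points agree. Near this point the diagonals through it are given by $z_i(x_i)=z_j(x_j)$. Since $C^n$ is proper, Theorem 3.1 gives (ii).

Now let $\mathcal C$ be any model. Then $F_n(\mathcal C)$ is the complement of a relative normal crossings divisor in a smooth projective $R$-scheme. This is the Fulton–MacPherson compactification [FM], which for a curve is the space of stable $n$-pointed curves that contract to $\mathcal C$ [Kn].

For such a compactification, every tame cover of the closed fibre lifts. Moreover the specialization map from the fundamental group of the geometric generic fibre to the tame fundamental group of the closed fibre is surjective ([Gr, XIII, 2.10], [LO, Appendix A]). By the Riemann existence theorem, the first of these groups is the profinite completion of the pure surface braid group. This proves (iii), (iv) and the last assertion.

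Conversely, suppose that (i) fails, and let $Z$ be a closed fibre of $F_n\to F_{n-1}$. By Lemma 4.3(a), every regular function on $Z$ extends to $F_n$. So every Artin–Schreier cover of the affine curve $Z$ extends to $F_n$. There are infinitely many such covers, so (iv) fails. Some of them are wildly ramified, so (ii) fails.

Suppose that a cover of $F_n$ lifts over a model $\mathcal C$. Restrict the lift to the fibre over an $R$-point of $F_{n-1}(\mathcal C)$ that lifts the point below $Z$. The relative form of Abhyankar's lemma shows that the cover is tame on $Z$. So (iii) also fails. ∎

**Corollary 4.4.** *Let $n\ge1$, let $Z$ be a closed fibre of $F_{n+1}\to F_n$, and consider the sequence*
$$\pi_1(Z)\xrightarrow{\ \iota\ }\pi_1(F_{n+1})\longrightarrow\pi_1(F_n)\longrightarrow1.$$

*a) If $C$ is projective of genus at least $2$, then the sequence is exact, and $\iota$ kills the wild inertia groups of $\pi_1(Z)$.*

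*b) In all other cases $\iota$ is injective. The sequence is then exact if and only if $n=1$ and $C$ is projective of genus $1$.*

*Proof.* The second map is always surjective, since the projection is smooth and surjective with geometrically connected fibres.

a) The assertion about inertia follows from Theorem 4.1(ii). For exactness, let $V\to F_{n+1}$ be a connected finite étale cover that has a section over $Z$. We must show that $V$ is pulled back from $F_n$.

The cover is tame along the disjoint sections $x_{n+1}=x_i$. So the normalization of $F_n\times C$ in $V$ is smooth and proper over $F_n$. Its Stein factorization is a finite étale cover $F'\to F_n$ [Gr, X, 1.2], and $V\to F'$ has connected fibres. The map $V\to F'\times_{F_n}F_{n+1}$ is a finite étale map of connected schemes. The section over $Z$ shows that it has degree one.

b) Injectivity is Lemma 4.3(b). If $C$ is an elliptic curve, then $F_2\cong C\times(C-\{0\})$. So for $n=1$ exactness follows from the Künneth formula for a product with a proper factor [Gr, X, 1.7].

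In the remaining cases, Lemma 4.3(a) gives a regular function $u$ on $F_{n+1}$ that vanishes on $Z$ and for which the cover $y^p-y=u$ is connected over $Z'$. This cover splits over $Z$, but it is not pulled back from $F_n$. ∎

## §5. Movable covers.

From now on $C$ is projective of genus at least $2$, except in Example 5.5(a). We fix $Z=C-\{c_1,\dots,c_n\}$ with $n\ge1$, and a connected $G$-Galois cover $Y\to C$ that is étale over $Z$. Let $\rho:\pi_1(Z)\to G$ be the corresponding surjection, and let $N\subset G$ be generated by the inertia groups.

**Lemma 5.1.** *The cover is movable if and only if $\rho$ is trivial on the kernel of $\iota:\pi_1(Z)\to\pi_1(F_{n+1})$.*

*Proof.* If the cover is movable, then $\rho$ factors through $\pi_1(F'\times_{F_n}F_{n+1})$. This is a subgroup of $\pi_1(F_{n+1})$, so $\rho$ kills $\ker\iota$.

Conversely, suppose that $\rho$ factors through the image $\Pi$ of $\iota$. Choose an open normal subgroup $W\subset\pi_1(F_{n+1})$ such that $\rho$ is trivial on $W\cap\Pi$. Then $\rho$ extends to $W\Pi$, via $W\Pi/W=\Pi/(W\cap\Pi)$. By Corollary 4.4(a), $W\Pi$ is the inverse image of an open subgroup of $\pi_1(F_n)$. That subgroup defines $F'$, and the extension of $\rho$ defines the required cover. ∎

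The sufficiency of the condition in Theorem 1.2(b) is essentially Grothendieck's theorem. We include the deduction.

**Proposition 5.2.** *If $p$ does not divide $|N|$, then the cover is movable.*

*Proof.* The curve $C'=Y/N$ is étale over $C$. Let $U\to F_{n+1}$ be its pullback under the last coordinate, and let $Z'\subset C'$ be the inverse image of $Z$. Then $\ker\iota$ is the kernel of $\pi_1(Z')\to\pi_1(U)$. We must show that it maps trivially to $N$.

We first remove the centre of $N$. Choose a prime $\ell$ not dividing $p|N|$, and write $H_1(Y,\mathbb F_\ell)$ as the direct sum of its $N$-invariants and a submodule $M$. A non-trivial subgroup $A\subset N$ has invariants of dimension $2g(Y/A)<2g(Y)$. So $N$ acts faithfully on $M$, and $M^N=0$. The $M$-Galois étale cover of $Y$ is thus Galois over $C'$ with group $N_1=M\rtimes N$, which has trivial centre and order prime to $p$.

The morphism $f:U\to F_n$ is the complement of a finite étale divisor in a smooth proper family of curves. By [Gr, XIII, Cor. 2.9], the sheaf $R^1f_*N_1$ is represented by a finite étale cover of $F_n$, compatibly with base change. Let $F'$ be the component that contains our $N_1$-cover of $Z'$.

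The points of $F'$ correspond to connected $N_1$-Galois covers, and these have no non-trivial automorphisms. So the families that exist étale locally on $F'$ glue to an $N_1$-Galois étale cover of $F'\times_{F_n}U$. Hence $\ker\iota$ maps trivially to $N_1$, and therefore to $N$. Lemma 5.1 now applies. ∎

For the converse we pass to topology. Suppose that the cover is tame. Choose a model $\mathcal C$, and lift the $c_i$ to sections. Let $T$ be a closed oriented surface of the same genus as $C$, with a set $P$ of $n$ marked points. Specialization, followed by $\rho$, gives a surjection
$$\rho_0:\pi_1^{\rm top}(T-P)\to G.$$
It takes a small loop around the $i$-th point to a generator of an inertia group over $c_i$.

**Proposition 5.3.** *Suppose that the cover is movable. Let $D\subset T$ be a closed disc whose boundary misses $P$. Then $\rho_0(\partial D)$ has order prime to $p$.*

*Proof.* By Lemma 5.1, there is a finite quotient $Q$ of $\pi_1(F_{n+1})$ such that $\rho$ factors through the image of $\pi_1(Z)$ in $Q$. By Theorem 4.1, the corresponding $Q$-Galois cover lifts to $F_{n+1}(\mathcal C)$. Its geometric generic fibre gives a homomorphism from the pure braid group $\pi_1^{\rm top}(F_{n+1}(T))$ to $Q$. The map $\rho_0$ factors through the image of $\pi_1^{\rm top}(T-P)$ under this homomorphism. So it suffices to show that the image of $\partial D$ in $Q$ has order prime to $p$.

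The boundary divisors of the Fulton–MacPherson compactification are indexed by the subsets $J\subset\{1,\dots,n+1\}$ with $|J|\ge2$. A small loop around the $J$-th divisor is conjugate to the full twist $\tau_J$ in any disc that contains exactly the points indexed by $J$. By the relative form of Abhyankar's lemma, the image of $\tau_J$ in $Q$ has order prime to $p$. We put $\tau_J=1$ if $|J|\le1$.

Let $J$ index the points of $P$ in $D$, and place the last point on $\partial D$. Form $\tau_J$ in a slightly smaller disc and $\tau_{J\cup\{n+1\}}$ in a slightly larger one. These two braids commute, and $\tau_{J\cup\{n+1\}}\tau_J^{-1}$ moves the last point once around $\partial D$. So its image in $Q$ has order prime to $p$. ∎

It remains to produce a disc that violates this condition. We do so by conjugating blocks of equal branch cycles, as in the theorem of Conway and Parker; see [FV, Appendix].

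*Proof of Theorem 1.2.* Part (a) follows from Lemma 5.1 and Corollary 4.4(a). One direction of (b) is Proposition 5.2.

For the other direction, suppose that the cover is movable, and hence tame. Let $I$ be a non-trivial inertia group. A product of normal subgroups of order prime to $p$ again has order prime to $p$. So it is enough to prove that the normal closure of $I$ has order prime to $p$.

Join a base point $*\in T-P$ to the points of $P$ by simple arcs that meet only at $*$. Each arc defines a loop around its endpoint, and hence an element of $G$, its *branch cycle*. At least $|G|^3$ of these elements generate conjugates of $I$. So one such element $\sigma$ is the branch cycle of at least $|G|^2$ arcs. Let $e$ be its order.

Let $\gamma\ne1$ lie in the normal closure of $I$. Since $G$ is finite, we may write
$$\gamma=\prod_{j=1}^r h_j\sigma h_j^{-1},\qquad h_j\in G,\quad r<|G|.$$

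Keep $re+1\le|G|^2$ of the arcs with branch cycle $\sigma$, and discard the others. Group the first $re$ of them, in their order around $*$, into $r$ consecutive batches of $e$. Thickening each batch and pushing it off $*$, we obtain disjoint discs $D_1,\dots,D_r$, joined to $*$ by arcs $a_1,\dots,a_r$ that meet only at $*$. Each $D_j$ contains exactly $e$ points of $P$, all with branch cycle $\sigma$ when reached through $a_j$. So $\rho_0(\partial D_j)=\sigma^e=1$.

Let $P'$ be the set of points of $P$ outside the discs. The restriction of $\rho_0$ to the complement of the discs then factors through a homomorphism $\rho':\pi_1^{\rm top}(T-P')\to G$. By van Kampen's theorem, $G$ is generated by $\sigma$ and the image of $\rho'$. That image contains $\sigma$, because of the last arc. So $\rho'$ is surjective. Choose loops $\alpha_j$ in $T-P'$ with $\rho'(\alpha_j)=h_j$.

Now drag each disc $D_j$ in turn around a loop that avoids the other discs and $*$, and that is homotopic in $T-P'$ to $a_j^{-1}\alpha_ja_j$. This gives a homeomorphism $\psi$ of $T$ that is the identity on each $D_j$ and near $P'\cup\{*\}$. The arc $\psi(a_j)$ is homotopic in $T-P'$ to $\alpha_ja_j$.

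The arcs $\psi(a_j)$ still meet only at $*$, and they leave it in the same order as before. Prolong $\psi(a_j)$ inside $D_j$ to one of the marked points there. Its branch cycle is $h_j\sigma h_j^{-1}$. A regular neighbourhood of the union of these $r$ arcs is a disc $D$ with $\rho_0(\partial D)$ conjugate to $\gamma$.

By Proposition 5.3, $\gamma$ has order prime to $p$. Since $\gamma$ was arbitrary, the normal closure of $I$ has order prime to $p$. ∎

If $G$ has trivial centre, then the connected tame $G$-Galois covers of $C$ that are étale outside $n$ ordered points have a fine moduli scheme $\mathcal H_{G,n}$, which is separated and étale over $F_n$ [We].

**Corollary 5.4.** *Suppose that $G$ has trivial centre, and let $Y\to C$ be a tame cover satisfying the hypothesis of Theorem 1.2(b). The connected component of $\mathcal H_{G,n}$ that contains it is finite over $F_n$ if and only if $p$ does not divide $|N|$.*

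*Proof.* If the component is finite over $F_n$, then its universal family shows that the cover is movable. Conversely, suppose that the cover is movable. The family over $F'$ is tame by Theorem 4.1, so all its fibres are connected, as in the proof of Corollary 4.4(a). It thus defines a map $F'\to\mathcal H_{G,n}$ over $F_n$. The image of this map is open, closed and finite over $F_n$. Now apply Theorem 1.2(b). ∎

**Examples 5.5.**

a) The hypothesis on the genus cannot be dropped. Let $C$ be an elliptic curve, and let $u$ be a function whose only pole is at the origin and has order prime to $p$. The equation $y^p-y=\sum_i u(x-c_i)$ defines an étale cover of $F_{n+1}$ that is wildly ramified at each $c_i$. On $\mathbb P^1$ with $n\ge3$, use the coordinate in which $(c_1,c_2,c_3)=(\infty,0,1)$, and take $y^p-y=x+\sum_{i\ge2}1/(x-c_i)$. So in genus $0$ and $1$ there are movable wild covers with arbitrarily many branch points.

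b) Let $G$ be a non-abelian simple group whose order is divisible by $p$. Then no connected $G$-Galois cover of $C$ with at least $|G|^4$ branch points is movable. Indeed, a movable cover is tame, and there are fewer than $|G|$ classes of non-trivial cyclic subgroups. So some class of inertia groups occurs at least $|G|^3$ times. The proof of Theorem 1.2(b) shows that its normal closure has order prime to $p$, but this normal closure is $G$.

c) Let $p$ be odd and $d\ge3$. Consider covers of $C$ of degree $d$, with monodromy group $S_d$, that are simply branched at $n\ge(d!)^3$ points. Here $N=S_d$. So every component of their Hurwitz scheme is finite over $F_n$ if $p>d$, and no component is finite over $F_n$ if $p\le d$. Thus in this range Fulton's condition $p>d$ is necessary for each individual component.
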